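\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title{The threshold for property (T) in sparse random complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Garland's method gives property (T) for sparse random $2$-complexes in which every edge lies in at least $15$ triangles. We prove that this is the true threshold. If every edge of a finite $2$-complex lies in at most $14$ triangles and its links have large girth, then its fundamental group acts properly on a Hilbert space. The action comes from a Gaussian field that is built by reversing a collapse of the universal cover. For complexes with three edge degrees $D_1,D_2,D_3$ and links of large girth, the transition occurs at $\sum_i\arcsin(D_i^{-1/2})=\pi/4$.
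\end{abstract}
Keywords: Random simplicial complex, threshold, property (T), Haagerup property, collapsibility.

\section{An informal introduction}

For a graph, being collapsible and being acyclic both mean being a forest. In dimension two the different ways of resembling a forest come apart. Let $X_2(n,p)$ be the random complex of Linial and Meshulam~\cite{LM}, which has a complete graph on $n$ vertices and contains each triangle independently with probability $p$. Put $p=c/n$ and disregard boundaries of tetrahedra. Then collapsibility is lost at $c\approx2.455$~\cite{ALLM,AL16} and acyclicity at $c\approx2.754$~\cite{AL15,LP}. The fundamental group is free below the first constant and not free above the second~\cite{New}.

There is a third way to resemble a forest. A group has the {\em Haagerup property} if, like a free group, it has a metrically proper action by affine isometries on a Hilbert space. At the other extreme is Kazhdan's {\em property} (T), the group-theoretic form of high-dimensional expansion, which says that every such action has a fixed point. A group with the Haagerup property has no infinite subgroup with property (T).

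The standard tool for proving (T) is Garland's method~\cite{Gar,BS,Zuk}. It applies when all vertex links have normalized second eigenvalue below $1/2$. For $X_2(n,p)$ it locates the threshold at $p=2\log n/n$~\cite{HKP}, where the obstruction is simply an edge that lies in no triangle. Our subject is the sparse regime, with such edges out of the way. Call the number of triangles that contain an edge its {\em degree}. If all degrees equal $D$ and the links are large random graphs, the eigenvalue is about $2\sqrt{D-1}/D$, so the method succeeds for $D\ge15$. This is only a sufficient condition, and it says nothing about the long stretch between $D=3$, where the numbers of edges and triangles balance, and $D=15$. We show that it misses nothing.

\begin{theorem}\label{fourteen}
There is a constant $g_0$ with the following property. Let $X$ be a simply connected simplicial $2$-complex in which all edges have degree at most $14$ and all links have girth at least $g_0$. Then every group that acts properly and cocompactly on $X$ has the Haagerup property.
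\end{theorem}

We also consider finite {\em triangle complexes}, which are glued from triangles and need not be simplicial. If the links of such a complex have girth at least $6$, its universal cover is CAT(0) in the equilateral metric, and hence simplicial and contractible. So Theorem~\ref{fourteen} applies to their fundamental groups.

Our random model is a variant of \.Zuk's permutation model~\cite{Zuk}. Start with the complete tripartite $2$-complex with parts of sizes $D_1,D_2,D_3\ge3$. An edge that misses part $i$ has {\em type} $i$, and its degree is $D_i$. Take $n$ copies of every edge and every triangle. For each incidence $e\subset\sigma$, glue the copies of $\sigma$ to the copies of $e$ according to an independent uniform permutation. The result $Y_n(D_1,D_2,D_3)$ is a random $n$-sheeted cover branched over the vertices. We write $Y_n(D)$ when the three degrees equal $D$, and a.a.s.\ for asymptotically almost surely.

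\begin{theorem}\label{regular}
If $D\ge15$, then $\pi_1(Y_n(D))$ a.a.s.\ has property (T). If $3\le D\le14$, then it a.a.s.\ has an infinite quotient with the Haagerup property, and so does not have property (T).
\end{theorem}

For unequal degrees the whole boundary between the two phases is explicit.

\begin{theorem}\label{three}
Let $Y=Y_n(D_1,D_2,D_3)$ and $\Theta=\sum_{i=1}^3\arcsin(D_i^{-1/2})$.
\begin{itemize}
\item[(i)] If $\Theta<\pi/4$, then $\pi_1(Y)$ a.a.s.\ has property (T).
\item[(ii)] If $\Theta>\pi/4$, there is a $g$ such that every component of $Y$ has a fundamental group with the Haagerup property whenever all links of $Y$ have girth at least $g$.
\end{itemize}
\end{theorem}

For fixed $g$, the girth condition holds with probability bounded away from zero. Indeed, the edge--triangle incidence graph of $Y$ is a random lift of a fixed graph, and the short cycle counts of such lifts are asymptotically Poisson~\cite{GJR}. So (i) remains true after conditioning on the girth. The case $\Theta=\pi/4$, which occurs for $(10,10,50)$, is left open.

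The method also handles Poisson degrees, up to a negligible set of triangles.

\begin{theorem}\label{poisson}
For every $c\le10$, a.a.s.\ one can delete $o(n^2)$ triangles from $X_2(n,c/n)$ so that the fundamental group of the remaining complex has the Haagerup property.
\end{theorem}

For comparison, at $c=10$ about $70\%$ of the triangles must be deleted to reach an acyclic complex. We do not claim that $10$ is optimal, and we do not know whether the deletion can be avoided.

The assertions that property (T) holds are not new in substance. They follow by combining the angle form of Garland's method~\cite{EJ,Kas} with the spectral theory of random lifts~\cite{BC}, and we include the short argument. Kazhdan groups acting on complexes with links of large girth appear in~\cite{LMW}, and examples of small degree and small girth in~\cite{CCKW}. Our contribution is the converse. The earlier proofs of the Haagerup property for groups of this kind that we know of all construct walls~\cite{OW,AO,Ash}. Ashcroft's link conditions~\cite{Ash}, which ask for suitable families of cutsets in the links, are the closest to our results. We use no walls, and in Theorem~\ref{fourteen} we assume nothing about the links except their girth and degrees.

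The plan is to put a Gaussian random height $h(x)$ on every vertex of $X$. The heights are defined up to a common additive constant, and their distribution is invariant under the group. If $\Var(h(x)-h(y))$ grows with the distance, the increments of $h$ form a proper cocycle. As in~\cite{AL16}, we combine a tree model with a well-chosen order of collapses. On a tree one can define a Markov field by extending it one step at a time. The links of $X$ are not trees, and our first step is to copy the short-range statistics of the tree field exactly onto a finite link. This is possible under a square summability condition of Kesten--Stigum type~\cite{KS}. Our second step is to glue the links together with Kikuchi's inclusion--exclusion formula~\cite{Kik}. That formula is in general only an approximation, though it is exact for decomposable models~\cite{Lau}. Here it is exact, because balls in $X$ collapse through vertices whose links are small trees. The tree fields are relatives of the Gaussian waves of~\cite{CGHV}.

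We can now state the criterion that drives all four theorems. Write $L_v$ for the link of $v$. Fix a Euclidean triangle $\tau$ and constants $\Delta$ and $0<\epsilon<1$. A {\em $(\tau,\Delta,\epsilon)$-complex} is a simply connected simplicial $2$-complex with the following structure.
\begin{itemize}
\item It has a piecewise Euclidean metric in which every triangle is a copy of $\tau$. Edges of degree $0$ have length $1$. All angles at a vertex $v$ have a common value $\theta_v$.
\item Every edge $e$ has degree at most $\Delta$ and carries a weight $q_e\in[0,1]$ with $(\deg e-1)q_e\le1-\epsilon$.
\end{itemize}
For a non-backtracking path $\gamma=x_0x_1\dots x_m$ in $L_v$, put $q_i=q_{vx_i}$ and define $C(\gamma)=C_m$ by
\begin{equation}\label{rec}
C_0=1,\qquad C_1=\cos\theta_v,\qquad C_{i+1}=(1+q_i)\cos\theta_v\,C_i-q_iC_{i-1}.
\end{equation}

\begin{theorem}\label{criterion}
For all $\tau,\Delta,\epsilon,K$ there is an $\ell$ with the following property. Let $\Gamma$ act properly and cocompactly on a $(\tau,\Delta,\epsilon)$-complex $X$, preserving the metric and the weights. Suppose that all links have girth greater than $2\ell+1$, and that for every $v$ and every vertex $x$ of $L_v$
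\begin{equation}\label{KS}
\sum_\gamma C(\gamma)^2\le K,
\end{equation}
where $\gamma$ runs over the non-backtracking paths in $L_v$ of length at most $\ell$ that start at $x$. Then $\Gamma$ has the Haagerup property.
\end{theorem}

\section{In full detail}

We begin with the proof of Theorem~\ref{criterion}. A {\em law} on a finite set $A$ is a nondegenerate centered Gaussian distribution on $\mathbb{R}^A$ modulo constants. We identify it with the density of the differences $h(a)-h(a_0)$, which does not depend on the choice of $a_0$. Affinely independent points $(z_a)_{a\in A}$ in a Euclidean space define a law by $h(a)=\langle z_a,G\rangle$, with $G$ a standard Gaussian vector.

In this way every triangle $\sigma$ gives a law $p_\sigma$ on its vertices. For an edge $e$, arrange the triangles that contain $e$ like the pages of a book, so that the unit normals to $e$ pointing into different pages have inner product $-q_e$. The Gram matrix of these normals has least eigenvalue at least $\epsilon$, so the arrangement exists and is nondegenerate. It gives a law $p_e$ on the vertices of the book, whose marginal on each page $\sigma$ is $p_\sigma$.

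Fix $v$ and write $L=L_v$. For a subtree $T\subset L$, let $T^+$ consist of the vertices of $T$ and their neighbors in $L$. If the edges of $L$ that meet $T$ also form a tree, put
\[
p_{v,T}=\prod_{x\in V(T)}p_{vx}\Big/\prod_{xy\in E(T)}p_{vxy}.
\]
Attaching a leaf $y$ to $x\in T$ multiplies this by $p_{vy}/p_{vxy}$, the conditional density of the new vertices given the triangle $vxy$. So $p_{v,T}$ is a law on $\{v\}\cup T^+$, and it restricts to $p_{v,T'}$ for subtrees $T'\subset T$.

We use the coordinates $f(x)=(h(x)-h(v))/|vx|$. Under $p_{v,T}$,
\begin{equation}\label{cov}
\Cov(f(x_0),f(x_m))=C(x_0\dots x_m)
\end{equation}
for every path in the tree on $T^+$. To see this, write $f(x_{i\pm1})=\cos\theta_v\,f(x_i)+\sin\theta_v\,\eta_\pm$, where $\eta_\pm$ correspond to two normals in the book of $vx_i$. Given the triangle $vx_{i-1}x_i$, this book is independent of $f(x_0)$, and the conditional mean of $\eta_+$ is $-q_i\eta_-$. Hence $\Cov(f(x_0),\eta_+)=-q_i\Cov(f(x_0),\eta_-)$, which is~(\ref{rec}).

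The first step closes up the cycles of the link.

\begin{lemma}\label{complete}
If $\ell=\ell(\tau,\Delta,\epsilon,K)$ is large enough, there is a positive definite matrix $A$ indexed by $V(L)$ such that $A(x,y)=C(\gamma)$ whenever $\gamma$ is a non-backtracking path of length at most $5$ from $x$ to $y$.
\end{lemma}

\begin{proof}
Let $Q_x$ and $Q_{xy}$ be the inverse covariance matrices of $p_{vx}$ and $p_{vxy}$ in the coordinates $f$, padded with zeros. For a subgraph $T\subset L$ put
\[
H_T=\sum_{x\in V(T)}Q_x-\sum_{xy\in E(T)}Q_{xy}.
\]
For a tree $T$ as above, $H_T$ is the inverse covariance matrix of $p_{v,T}$. Its spectrum lies in $(0,M]$ for some $M=M(\tau,\Delta,\epsilon)$, because the $Q_x$ are uniformly bounded and each coordinate occurs in at most $\Delta+1$ of them. The symmetric matrix $H_L$ need not be positive.

Put $\delta=1/(2M)$ and $N=\sum_{j\le5}\Delta^j$, and choose $\rho>0$ with $\rho(1+K)N<\delta$. The function $1/\max(t,\rho)-\delta$ is continuous and positive on $[0,M]$, so it is within $\rho$ of $P(t)^2$ for some real polynomial $P$. Then
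\begin{equation}\label{approx}
|t^{-1}-\delta-P(t)^2|\le\rho(1+t^{-2})\qquad(0<t\le M).
\end{equation}
Set $r=4\deg P+5$ and $\ell=r+6$.

Let $x,y$ be at distance at most $5$, and let $T$ be the ball of radius $r$ around $x$ in $L$. The entries of $H_L$ vanish beyond distance $2$. The rows of $H_L$ and $H_T$ agree at every vertex within distance $r-1$ of $x$. Therefore
\[
P(H_L)^2(x,y)=P(H_T)^2(x,y).
\]
All of $T^+$ is within distance $\ell$ of both $x$ and $y$. By~(\ref{KS}) and~(\ref{cov}), the columns of $H_T^{-1}$ indexed by $x$ and $y$ have squared norm at most $K$. Expand in eigenvectors of $H_T$ and use~(\ref{approx}) and Cauchy--Schwarz to get
\[
\left|H_T^{-1}(x,y)-\delta\,1_{x=y}-P(H_L)^2(x,y)\right|\le\rho(1+K).
\]
Here $H_T^{-1}(x,y)$ is the required value $C(\gamma)$. So the required entries are attained by a matrix $A=P(H_L)^2+\delta I+E$, where $E$ is symmetric and has at most $N$ nonzero entries per row, each of absolute value at most $\rho(1+K)$. Since $\|E\|<\delta$, the matrix $A$ is positive definite.
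\end{proof}

Among the matrices in Lemma~\ref{complete}, exactly one has maximal determinant, by compactness and the strict concavity of $\log\det$. Taking it as the covariance of $f$ defines a law $p_v$ on $v$ and its neighbors. The choice is canonical, so the family $(p_v)$ is $\Gamma$-equivariant. By~(\ref{cov}), for every subtree $T\subset L_v$ of diameter at most $3$,
\begin{equation}\label{markov}
\text{the marginal of $p_v$ on $\{v\}\cup T^+$ is $p_{v,T}$.}
\end{equation}

The second step uses the geometry of $X$. Fix a base vertex $o$ and call the graph distance from $o$ the {\em level}. A {\em parent} of $v$ is a neighbor of lower level. Since the links have girth at least $7$, the complex is $7$-systolic, and we quote the following facts from~\cite{JS} (see also~\cite{Che}).
\begin{itemize}
\item[(a)] Any three pairwise adjacent vertices span a triangle.
\item[(b)] The parents of a vertex are pairwise adjacent.
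\item[(c)] Two adjacent vertices of equal level have a common parent.
\item[(d)] The $1$-skeleton is Gromov hyperbolic.
\end{itemize}
For a vertex set $S$, let $N[S]$ consist of $S$ and its neighbors. A finite nonempty $S$ is {\em closed} if it contains all parents of its vertices. Define a function of the heights on $N[S]$ by
\[
p_S=\prod_{v\in S}p_v\;\prod_{\sigma\subset S}p_\sigma\Big/\prod_{e\subset S}p_e .
\]
This formula makes no reference to $o$.

\begin{lemma}\label{glue}
If $S$ is closed, then $p_S$ is a law on $N[S]$. If $S\subset U$ are both closed, then $p_S$ is the marginal of $p_U$.
\end{lemma}

\begin{proof}
For $S=\{o\}$ we have $p_S=p_o$. Otherwise let $v\in S$ have maximal level $k$, and put $S'=S\setminus\{v\}$, which is closed. Let $T$ be the subgraph of $L_v$ induced on the neighbors of $v$ in $S'$. By (a) and (b), the parents of $v$ span a vertex or an edge of $T$. By (c), every other vertex of $T$ is adjacent to a parent. So $T$ is a tree of diameter at most $3$. In other words, $v$ can be removed from the complex spanned by $S$ by elementary collapses.

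We claim that
\begin{equation}\label{meet}
N[v]\cap N[S']=\{v\}\cup T^+ .
\end{equation}
The inclusion $\supset$ is clear. Let $y\in N[S']$ be a neighbor of $v$. If $y$ has level $k-1$, then $y\in T$. If it has level $k$, then $y\in T^+$ by (c). If it has level $k+1$, then it has a parent $s\in S'$. By (b), $s$ is adjacent to $v$, so $s\in T$ and $y\in T^+$. This proves~(\ref{meet}).

The edges and triangles of $S$ that contain $v$ correspond to the vertices and edges of $T$. Hence
\begin{equation}\label{step}
p_S=p_{S'}\cdot p_v/p_{v,T}.
\end{equation}
By~(\ref{markov}) and~(\ref{meet}), the last ratio is a Gaussian conditional density for the heights on $N[S]\setminus N[S']$, given those on $\{v\}\cup T^+$. We say that $v$ {\em introduces} the vertices of $N[S]\setminus N[S']$. The first assertion follows by induction.

For the second, order $U$ by level, and within each level put the vertices of $S$ first. Initial segments are closed, so~(\ref{step}) writes $p_U$ as $p_o$ times one factor for each other vertex. If $v\in S$, then all earlier neighbors of $v$ lie in $S$. Its factor, and the set that it introduces, are thus the same as in the corresponding product for $p_S$. It follows that the vertices introduced by $U\setminus S$ lie outside $N[S]$, and do not occur in the factors of $S$. Integrating them out in reverse order leaves $p_S$.
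\end{proof}

Apply Lemma~\ref{glue} to the balls $B_k(o)$. This gives a Gaussian field $h$ on all vertices of $X$, defined modulo constants. Its distribution does not depend on $o$. Indeed, if $o'$ is adjacent to $o$, then $S=B_k(o)\cup B_k(o')$ lies between $B_k(o)$ and $B_{k+1}(o)$, and likewise for $o'$. So $S$ is closed for both base vertices, and both fields have law $p_S$ on $N[S]$. Consequently the distribution of $h$ is $\Gamma$-invariant.

\begin{claim}\label{growth}
There is a $\kappa>0$ such that $\Var(h(x)-h(o))\ge\kappa\lfloor m/3\rfloor$ for every vertex $x$ of level $m$.
\end{claim}

\begin{proof}
Let $S_k$ be the set of vertices of level $k$ on geodesics from $o$ to $x$. By (d), these sets have uniformly bounded diameter. Each union $S_{\le k}$ is closed. Let $Z_k$ be the conditional expectation of $h(x)-h(o)$ given the height differences on $N[S_{\le k}]$. We show by downward induction that
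\[
Z_k=\sum_{y\in N[S_k]}\lambda_k(y)h(y)-h(o),\qquad\sum_y\lambda_k(y)=1 .
\]
This is clear for $k=m$. To pass from $k+1$ to $k$, undo the steps~(\ref{step}) for the vertices $v\in S_{k+1}$ one at a time. Each height introduced by $v$ is replaced by its conditional mean, which is a combination of heights on $N[v]$ with coefficients summing to $1$. At the end the support lies in $N[S_{k+1}]\cap N[S_{\le k}]$. A vertex of this intersection either has level $k$ and belongs to $S_k$, or has level $k+1$ and has a parent in $S_k$. This completes the induction.

The supports of $\lambda_k$ and $\lambda_{k+3}$ are disjoint. So $Z_{k+3}-Z_k$ is a combination of heights on a set of bounded diameter, with coefficients of sum $0$ and $\ell^1$-norm at least $2$. There are finitely many such sets modulo $\Gamma$, and $h$ is nondegenerate on each of them. Hence $\Var(Z_{k+3}-Z_k)\ge\kappa$ for a uniform $\kappa>0$. The claim follows because martingale increments are orthogonal.
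\end{proof}

By invariance, $\Gamma$ acts by orthogonal operators on the closed span in $L^2$ of the differences $h(x)-h(y)$. The map $g\mapsto h(go)-h(o)$ is a cocycle for this representation, and it is proper by Claim~\ref{growth}. This proves Theorem~\ref{criterion}.

\medskip

We turn to the applications. The matrix of the recursion~(\ref{rec}) is
\[
W(q)=\begin{pmatrix}(1+q)\cos\theta_v&-q\\1&0\end{pmatrix}.
\]

\begin{proof}[Proof of Theorem~\ref{fourteen}]
Use equilateral triangles and give every edge the weight $t^2$, where $t=\tan(\pi/12)=2-\sqrt3$. Since $1+t^2=4t$, the matrix $W(t^2)$ has the double eigenvalue $t$. So $|C(\gamma)|=O((m+1)t^m)$ for paths of length $m$. At most $14\cdot13^{m-1}$ such paths start at any vertex, and
\[
13t^2=0.933\ldots<1 .
\]
This one inequality gives both the condition on the weights and~(\ref{KS}), with $K$ independent of $\ell$. Theorem~\ref{criterion} applies.
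\end{proof}

Write $\alpha_i=\arcsin(D_i^{-1/2})$. Given positive $\beta_1,\beta_2,\beta_3$ with sum $\pi/4$, let $\tau(\beta)$ be a Euclidean triangle whose sides $i$ and $j$ meet at the angle $\pi/2-\beta_i-\beta_j$. The same family of triangles serves on both sides of the threshold.

\begin{proof}[Proof of Theorem~\ref{three}(ii)]
Choose $0<\beta_i<\alpha_i$ with sum $\pi/4$ and put $t_i=\tan\beta_i$, so that $(D_i-1)t_i^2<1$. Make every triangle a copy of $\tau(\beta)$, with side $i$ on the edge of type $i$, and give that edge the weight $t_i^2$. A path in a link alternates between two types $i,j$, and there $\cos\theta_v=\sin(\beta_i+\beta_j)$. The matrix $W(t_i^2)W(t_j^2)$ has determinant $t_i^2t_j^2$ and trace
\[
(1+t_i^2)(1+t_j^2)\sin^2(\beta_i+\beta_j)-t_i^2-t_j^2=2t_it_j .
\]
So it has the double eigenvalue $t_it_j$. The paths of length $m$ therefore contribute
\[
O\Big((m+1)^2\big[(D_i-1)t_i^2\,(D_j-1)t_j^2\big]^{m/2}\Big)
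\]
to~(\ref{KS}), and this is summable. Apply Theorem~\ref{criterion} to the universal cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{three}(i)]
Over each base vertex, the links of $Y$ form a uniform random $n$-lift of some $K_{D_i,D_j}$. By~\cite{BC}, the new eigenvalues of a random lift are a.a.s.\ within $o(1)$ of the spectrum of the universal covering tree. Here that tree has spectral radius $\sqrt{D_i-1}+\sqrt{D_j-1}$, and the nontrivial old eigenvalues are $0$. So a.a.s.\ each lift is connected, with normalized second eigenvalue at most $\sin(\alpha_i+\alpha_j)+o(1)$. Choose $\beta_i>\alpha_i$ with sum $\pi/4$. For some fixed $\kappa>0$, the eigenvalue is then at most
\[
\lambda_{ij}=(1-\kappa)\sin(\beta_i+\beta_j).
\]

Take a unitary representation $V$ of $\pi_1(Y)$. Consider the Hilbert space of equivariant maps $\phi$ from the triangles of the universal cover to $V$, with the norm summed over a fundamental set. Let $P_i$ average over the triangles that share an edge of type $i$. Put $R_i=I-P_i$, $R=R_1+R_2+R_3$ and $a_i=\|R_i\phi\|$.

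For $i\ne j$, group the triangles by their vertex in the third part. This identifies the space with $\bigoplus_v\ell^2(E(L_v))\otimes V$, where $P_i$ and $P_j$ act on the first factors. By Jordan's lemma on pairs of projections, these factors split orthogonally into invariant lines and planes. On the lines, $R_i$ and $R_j$ commute. On the planes they have rank one, and the cosine of the angle between their ranges is at most $\lambda_{ij}$. Hence $\operatorname{Re}\langle R_i\phi,R_j\phi\rangle\ge-\lambda_{ij}a_ia_j$.

The matrix with diagonal entries $1$ and off-diagonal entries $-\sin(\beta_i+\beta_j)$ is positive semidefinite, being the Gram matrix of the outer unit normals of $\tau(\beta)$. Therefore
\[
\|R\phi\|^2\ge\sum_ia_i^2-\sum_{i\ne j}\lambda_{ij}a_ia_j\ge\kappa\sum_ia_i^2=\kappa\langle R\phi,\phi\rangle .
\]
So $R$ has no spectrum in $(0,\kappa)$. Almost invariant vectors in $V$ give unit vectors $\phi$ with $\|R\phi\|$ arbitrarily small, and hence a nonzero element of $\ker R$. As the links are connected, this element is a constant map, and its value is an invariant vector. This is property (T).
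\end{proof}

In Theorem~\ref{regular} we do not condition on the girth, so a few short cycles have to be removed.

\begin{proof}[Proof of Theorem~\ref{regular}]
For $D\ge15$ we have $3\arcsin(D^{-1/2})<\pi/4$, and Theorem~\ref{three}(i) applies. Let $3\le D\le14$ and $Y=Y_n(D)$. As in the previous proof, $Y$ is a.a.s.\ connected and has $3D$ vertices.

Let $B$ be the edge--triangle incidence graph of $Y$. It is a random lift of a fixed graph of girth $6$. Fix a large constant $m$. By a first moment computation, a.a.s.\ $B$ has $o(n)$ cycles of length at most $m$, and they are at distance more than $m$ from one another. On each of them choose a node that is an edge of $Y$. Contract every chosen edge to a point. At the same time, flatten each of the $D$ triangles that contain it, fusing the other two sides into one edge of degree $2D-2$. Call the resulting triangle complex $Y'$. Edge loops of $Y'$ lift to $Y$ after inserting chosen edges, so $\pi_1(Y)\to\pi_1(Y')$ is onto.

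A cycle of length $k$ in the incidence graph of $Y'$ gives a cycle of length at most $2k$ in $B$ that avoids the chosen nodes. So the links of $Y'$ have girth greater than $m/4$. In particular, the universal cover of $Y'$ is simplicial and contractible. But $Y'$ has at most $3D$ vertices and order $n$ edges, so it is not simplicial. Thus $\pi_1(Y')$ is nontrivial and torsion-free, and so infinite.

Use equilateral triangles. Give the fused edges weight $0$, and all others weight $t^2$ with $t=\tan(\pi/12)$. If $m\ge10\ell+20$, a non-backtracking link path of length $j\le\ell$ cannot meet fused edges that arise from two different chosen edges. So it meets at most $14$ fused edges. Its product of matrices then consists of at most $15$ powers of $W(t^2)$, separated by copies of $W(0)$, and $|C(\gamma)|=O((j+1)^{15}t^j)$. The number of such paths from a given vertex is $O(13^j)$. The implied constants are absolute, so~(\ref{KS}) holds with an absolute $K$. Take $\ell$ from Theorem~\ref{criterion} and then choose $m$. It follows that $\pi_1(Y')$ has the Haagerup property.
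\end{proof}

It remains to treat $X_2(n,c/n)$. We use equilateral triangles and the weights
\[
q_e=1/\max(13,\deg e).
\]
For $c=10$, a link converges locally to the Galton--Watson tree with Poisson$(10)$ offspring.

\begin{claim}\label{GW}
In this tree, the sum of $C(\gamma)^2$ over all non-backtracking paths from the root has a finite expectation $u$.
\end{claim}

\begin{proof}
By size-biasing, $u=\sum_m10^m\,\E C_m^2$. Here $C_m$ obeys~(\ref{rec}) with $\cos\theta_v=1/2$, and the $q_i$ are independent copies of $1/\max(13,\xi+2)$, where $\xi$ is Poisson$(10)$. Summing the Poisson series gives
\[
0.0730<\mu:=\E q_i<0.0731,\qquad s^2:=\Var q_i<5\cdot10^{-5}.
\]
Put $a=(1+\mu)/2$ and $F_i=C_i/2-C_{i-1}$. The recursion becomes
\[
C_{i+1}=aC_i-\mu C_{i-1}+(q_i-\mu)F_i .
\]
Let $\bar C_m$ be its solution when all $q_i$ equal $\mu$. Let $G_j$ solve that same deterministic recursion with $G_{-1}=0$ and $G_0=1$. Since $a^2<4\mu$, both characteristic roots have modulus $\sqrt\mu$, and $|G_j|\le(j+1)\mu^{j/2}$. As $10\mu<0.731$, the sum $\bar u=\sum_m10^m\bar C_m^2$ is finite, and
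\[
\sum_{j\ge0}10^jG_j^2\le\frac{1+10\mu}{(1-10\mu)^3}<90 .
\]
Now
\[
C_m=\bar C_m+\sum_{i=1}^{m-1}G_{m-1-i}(q_i-\mu)F_i ,
\]
and the terms on the right are orthogonal, because $F_i$ depends only on $q_1,\dots,q_{i-1}$. Let $u_J=\sum_{m\le J}10^m\,\E C_m^2$. Minkowski's inequality gives
\[
\sum_{1\le i\le J}10^i\,\E F_i^2\le(1/2+\sqrt{10})^2u_J\le13.5\,u_J .
\]
Hence
\[
u_J\le\bar u+s^2\cdot10\cdot90\cdot13.5\,u_J\le\bar u+0.61\,u_J ,
\]
so $u_J$ is bounded independently of $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poisson}]
First let $c=10$. Fix $\Delta\ge13$ and $K\ge1$, put $\epsilon=1/\Delta$, and take $\ell$ from Theorem~\ref{criterion}. Call an edge {\em bad} if its degree exceeds $\Delta$, or if for one of its two orientations $vx$ either~(\ref{KS}) fails at $x\in L_v$ or $x$ lies on a cycle of length at most $2\ell+1$ in $L_v$. Delete every triangle that contains a bad edge, and keep the original weights.

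Deleting triangles lowers degrees and removes terms from~(\ref{KS}), without changing the remaining terms. So the universal cover of what is left satisfies the hypotheses of Theorem~\ref{criterion}. The same holds after any further deletion of triangles, which takes care of $c<10$ by the usual coupling.

By local convergence, Claim~\ref{GW} and Markov's inequality, the expected number of deleted triangles is at most
\[
\binom n2\Big(\E\big[\xi\,1_{\xi>\Delta}\big]+\frac{2\Delta u}{K}+o(1)\Big).
\]
The bracket can be made arbitrarily small by choosing first $\Delta$ and then $K$. Thus the least number of triangles that have to be deleted has expectation $o(n^2)$, and it is a.a.s.\ $o(n^2)$.
\end{proof}

\end{document}
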